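\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\let\leq\leqslant
\let\geq\geqslant
\newtheorem{theorem}{}[section]
\newtheorem{lemma}[theorem]{}
\newtheorem{claim}[theorem]{}
\DeclareMathOperator{\pw}{pw}
\DeclareMathOperator{\cl}{cl}
\newcommand{\A}{\mathsf{A}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\del}{\backslash}

\begin{document}

\title{An excluded forest theorem for matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every apex-forest $H_1$, outerplanar graph $H_2$ and positive integer $n$, every matroid of sufficiently large pathwidth has $M(H_1)$, $M(H_2)$ or $U_{n,2n}$ as a minor. No representability is assumed, and all three outcomes are needed. This is the matroid counterpart of the excluded forest theorem of Robertson and Seymour, the search for which led to Seymour's 1993 conjecture on $2$-connected graphs.
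\end{abstract}

\maketitle

\section{Introduction}

The \emph{connectivity function} of a matroid $M$ with ground set $E$ and rank function $r$ is $\lambda(X):=r(X)+r(E-X)-r(E)$. The \emph{pathwidth} $\pw(M)$ is the least $k$ such that $E$ has a linear ordering in which every initial segment $X$ satisfies $\lambda(X)\leq k$. This parameter was introduced by Kashyap~\cite{Kashyap}. For the matroid of a linear code, it measures the state complexity of the best trellis for the code.

For graphs, large pathwidth is explained by the excluded forest theorem of Robertson and Seymour~\cite{RS83}.

\begin{theorem}\label{forest}
A minor-closed class of graphs has bounded pathwidth if and only if it omits some forest.
\end{theorem}

This statement does not transfer to matroids, because the cycle matroid of a forest has pathwidth $0$. As Dang and Thomas~\cite{DT} explain, it was the wish for a matroid version of~\ref{forest} that led Seymour to ask about $2$-connected graphs (see~\cite{Dean}). An \emph{apex-forest} is a graph that becomes a forest when a suitable vertex is deleted. Seymour conjectured that the $2$-connected graphs excluding a fixed apex-forest and a fixed outerplanar graph as minors have bounded pathwidth. This was proved by Dang and Thomas~\cite{DT}, and by Huynh, Joret, Micek, and Wood~\cite{HJMW}. Here we solve the matroid problem itself.

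\begin{theorem}\label{main}
For every apex-forest $H_1$, outerplanar graph $H_2$ and integer $n\geq1$, there is an integer $p$ such that every matroid of pathwidth at least $p$ has $M(H_1)$, $M(H_2)$ or $U_{n,2n}$ as a minor.
\end{theorem}

It follows that there are exactly three minimal minor-closed classes of matroids of unbounded pathwidth: the uniform matroids, and the classes generated by the cycle matroids of apex-forests and of outerplanar graphs. Over a fixed finite field the uniform outcome disappears, and only Seymour's two families remain. To our knowledge, this is new even for binary matroids. Forests themselves reappear when the theorem is stated in terms of fundamental graphs.

\begin{theorem}\label{fundamental}
For every forest $F$ and integer $n\geq 1$, every matroid of sufficiently large pathwidth has a $U_{n,2n}$ minor, or has a basis whose fundamental graph contains the $1$-subdivision of $F$ as an induced subgraph.
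\end{theorem}

We work with one family of graphic matroids and its dual. Start with the complete binary tree of height $\ell$. Add a new vertex, join it to every leaf, and join it to the root by one further edge, the \emph{root edge}. Let $\A_\ell$ be the cycle matroid of this graph. Both results above follow from the next one.

\begin{theorem}\label{mainA}
For all $\ell,n\geq1$, every matroid of sufficiently large pathwidth has $\A_\ell$, $\A_\ell^*$ or $U_{n,2n}$ as a minor.
\end{theorem}

Apart from~\cite{DT,HJMW}, the closest earlier work is as follows. Boja\'nczyk and Ohlmann~\cite{BO} found the unavoidable induced subgraphs in graphs of bounded cliquewidth and large linear cliquewidth. Using this and a grid theorem, Choi and Oum~\cite{CO} proved that graphs of large linear rank-width contain every fixed tree as a vertex-minor. Minors of binary matroids correspond to the more restrictive pivot-minors of bipartite graphs~\cite{Oum}, and the binary case of~\ref{fundamental} says that bipartite graphs of large linear rank-width contain the $1$-subdivision of every fixed tree as a pivot-minor. Gollin, Hendrey, Mayhew, and Oum~\cite{GHMO} found large fan minors in matroids of bounded branchwidth and large branch-depth, and we borrow their use of fundamental graphs.

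Two difficulties arise for arbitrary matroids. First, the two sides of a separation of bounded order can interact in unboundedly many ways, so the finite-state methods of~\cite{BO} are not available. Second, the grid theorem of Geelen, Gerards, and Whittle~\cite{GGW} does not apply. Our proof uses neither. When the branchwidth is small, we build $\A_\ell$ or $\A_\ell^*$ from the root downwards. When it is large, we build from the leaves upwards, by putting elements of a highly connected set in series or in parallel while keeping the set highly connected.

Section~\ref{sec:universal} describes the matroids $\A_\ell$, and Section~\ref{sec:conn} collects standard tools. Section~\ref{sec:small} treats small branchwidth. Sections~\ref{sec:rigid} and~\ref{sec:pairs} produce the series and parallel pairs needed for large branchwidth. The results above are deduced in Section~\ref{sec:proofs}. We make no attempt to estimate $p$.

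\section{Universality}\label{sec:universal}

Our notation follows Oxley~\cite{Oxley}, and $X+e$ stands for $X\cup\{e\}$. A \emph{rooted matroid} is a connected matroid with at least two elements, one of which is its \emph{root}. A \emph{rooted minor} is a minor that is a rooted matroid with the same root, taken up to isomorphism. Let $\I$ be the rooted $U_{1,2}$, which is a rooted minor of every rooted matroid.

Let $M_1$ and $M_2$ be rooted matroids with roots $a_1$ and $a_2$. Take $U_{1,3}$ on $\{a,a_1,a_2\}$, attach $M_1$ and $M_2$ by $2$-sums, and let $a$ be the root. The result is the \emph{parallel composition} $M_1\parallel M_2$. (A $2$-sum with $\I$ merely renames an element.) Using $U_{2,3}$ instead gives the \emph{series composition} $M_1\cdot M_2$. The two operations are dual to each other and monotone under rooted minors, and both results contain $M_1$ and $M_2$ as rooted minors. Rooting $\A_\ell$ at its root edge, we have $\A_0=\A_0^*=\I$ and
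\begin{equation}\label{eq:rec}
\A_{\ell+1}=(\A_\ell\cdot\I)\parallel(\A_\ell\cdot\I),\qquad
\A^*_{\ell+1}=(\A^*_\ell\parallel\I)\cdot(\A^*_\ell\parallel\I).
\end{equation}

\begin{lemma}\label{universal}
For every apex-forest $H_1$ and outerplanar graph $H_2$, there is an $\ell$ such that $M(H_1)$ is a minor of $\A_\ell$ and $M(H_2)$ is a minor of $\A_\ell^*$.
\end{lemma}

\begin{proof}
After subdividing edges, we may assume that both graphs are simple. Deleting the root edge from the graph defining $\A_\ell$ gives the graph $\Gamma_\ell^+$ of~\cite{HJMW}. By~\eqref{eq:rec}, $\A_\ell^*$ is the cycle matroid of the outerplanar graph $\nabla_\ell$ of~\cite{HJMW} with its outer non-root edges doubled. By~\cite[2.2 and 2.4]{HJMW}, $H_1$ is a minor of $\Gamma_\ell^+$ and $H_2$ is a minor of $\nabla_\ell$ for all large $\ell$.
\end{proof}

For a forest $F$, let $\widehat F$ be obtained by adding a vertex adjacent to all vertices of $F$. The next fact is well known.

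\begin{lemma}\label{unbounded}
The pathwidth of $\A_\ell$, and hence of $\A_\ell^*$, tends to infinity with $\ell$.
\end{lemma}

\begin{proof}
Let $T_1$ be an edge, and form the tree $T_{p+1}$ by joining a new vertex to three copies of $T_p$. By~\ref{universal}, it suffices to show by induction that $\pw(M(\widehat T_p))\geq p$. This is clear for $p=1$. Order $M=M(\widehat T_{p+1})$, and let $X_1,X_2,X_3$ be the edge sets of the three copies of $\widehat T_p$. There are initial segments $S_i$ with $\lambda_{M|X_i}(S_i\cap X_i)\geq p$, say $S_1\subseteq S_2\subseteq S_3$. The edges not incident with the second copy of $T_p$ form a connected restriction that contains $X_1\cup X_3$, and so is split by $S_2$. Its direct sum with $M|X_2$ is a restriction of $M$. Thus $\lambda(S_2)\geq p+1$.
\end{proof}

\section{Connectivity}\label{sec:conn}

The facts in this section are standard; see~\cite[Chapter 8]{Oxley}. The function $\lambda(X)=r(X)+r^*(X)-|X|$ is symmetric, submodular and invariant under duality. For $e\notin X$, the difference $\lambda(X+e)-\lambda(X)$ is $1$, $0$ or $-1$ according as $e$ lies in neither, one or both of $\cl(X)$ and $\cl^*(X)$. If $N$ is a minor of $M$, then
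\[
\lambda_N(X\cap E(N))\leq\lambda_M(X)\leq\lambda_N(X\cap E(N))+|E(M)-E(N)|.
\]

\begin{lemma}\label{loss}
If $N$ is a minor of $M$, $S\subseteq X\subseteq E(N)$, and $\phi\in\{r,r^*,\lambda\}$, then
$0\leq\phi_M(S)-\phi_N(S)\leq\phi_M(X)-\phi_N(X)$.
\end{lemma}

\begin{proof}
For $r$ this is submodularity, and for $r^*$ it follows by duality. Adding the two gives the result for $\lambda$.
\end{proof}

The Bixby--Coullard inequality states that, for $X,Y\subseteq E-e$,
\begin{equation}\label{eq:BC}
\lambda_{M\del e}(X)+\lambda_{M/e}(Y)\geq\lambda(X\cap Y)+\lambda((X\cup Y)+e)-1.
\end{equation}
For disjoint sets $X$ and $R$, let $\kappa(X,R):=\min\{\lambda(S):X\subseteq S\subseteq E-R\}$. For fixed $R$, this is the rank function of a matroid on $E-R$. We use Tutte's linking theorem~\cite{Tutte}.

\begin{theorem}\label{linking}
For disjoint $X,R\subseteq E(M)$, there is a minor $N$ of $M$ with ground set $X\cup R$ and $\lambda_N(X)=\kappa_M(X,R)$.
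\end{theorem}

Suppose that $H\subseteq Y$ and $\kappa(H,E-Y)=\lambda(Y)$. By~\ref{linking} and~\ref{loss}, there is a minor $N$ on $H\cup(E-Y)$ in which $r$, $r^*$ and $\lambda$ are unchanged on all subsets of $E-Y$. In particular, $\lambda_N(H\cup T)=\lambda_M(Y\cup T)$ for all $T\subseteq E-Y$. We say that $N$ is obtained by \emph{shrinking $Y$ to $H$}.

A \emph{hierarchy} of $M$ is a laminar family of subsets of $E$, containing $E$, in which every member with at least two elements is the disjoint union of two smaller members. Its \emph{width} is the maximum of $\lambda$ over its members. The \emph{branchwidth} of $M$ is the minimum width of a hierarchy. (The usual convention adds $1$.) Intersecting all members with the ground set of a minor gives a hierarchy of that minor.

A set $W$ is \emph{well-linked} if $\lambda(S)\geq\min\{|W\cap S|,|W-S|\}$ for all $S\subseteq E$. Subsets of well-linked sets are well-linked, and a set that is well-linked in a minor of $M$ is well-linked in $M$. Oum and Seymour~\cite[Theorem 5.2]{OS} proved the following.

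\begin{theorem}\label{welllinked}
Every matroid of branchwidth greater than $k$ has a well-linked set of size $k$.
\end{theorem}

Finally, sets $X_1,\dots,X_m$ are \emph{skew} if $r(\bigcup_i X_i)=\sum_i r(X_i)$. This holds if each $X_i$ is skew to the union of the preceding ones.

\section{Splitting Matroids of Small Branchwidth}\label{sec:small}

When the branchwidth is bounded, the uniform outcome is not needed.

\begin{theorem}\label{small}
For all $\ell,w\geq 1$, every matroid of branchwidth at most $w$ and sufficiently large pathwidth has $\A_\ell$ or $\A_\ell^*$ as a minor.
\end{theorem}

The \emph{fundamental graph} $G$ of a basis $B$ has vertex set $E$, and joins each $e\notin B$ to the other elements of the circuit in $B+e$. For $S\subseteq E$, the induced subgraph $G[S]$ is a fundamental graph of the minor $M[S]:=(M/(B-S))|S$, and $G[S]$ and $M[S]$ have the same components. If $B$ contains a basis of $S$, then $M[S]=M|S$.

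Let $\mu(X)$ be the maximum pathwidth of a minor of $M$ whose ground set is contained in $X$. If $N$ is any minor with ground set $X$, then by~\ref{loss}, each initial segment $S$ of an optimal ordering of $N$ has $\lambda_M(S)\leq\pw(N)+\lambda_M(X)$. Hence
\begin{equation}\label{eq:mu}
\pw(N)\geq\mu(X)-\lambda_M(X).
\end{equation}
Concatenating such orderings shows that if $\emptyset=S_0\subseteq\dots\subseteq S_m=E$ and $\lambda(S_i)\leq w$ for all $i$, then
\begin{equation}\label{eq:chain}
\pw(M)\leq 3w+\max_i\mu(S_i-S_{i-1}).
\end{equation}

\begin{proof}[Proof of~\ref{small}]
A \emph{$(k,p)$-hierarchy} is a hierarchy of width at most $w$ in which every member $X$ has $\lambda(X)\leq k$ or $\mu(X)\leq p$. Let $\MM(k,p)$ be the class of matroids with a $(k,p)$-hierarchy and no $\A_\ell$ or $\A_\ell^*$ minor. It is closed under minors and duality. We prove by induction on $k\geq-1$ that $\MM(k,p)$ has bounded pathwidth for every $p\geq0$. The case $k=w$ is the theorem. The case $k=-1$ holds because $E$ is a member.

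Fix $k,p\geq0$, and let $M\in\MM(k,p)$ be given with its hierarchy. A statement of the form `if $x$ is large, then $y$ is large' will mean that $y$ exceeds any prescribed $q$ once $x$ exceeds a bound depending only on $q,\ell,w,k,p$.

A \emph{piece} is the ground set of a component of $M|X$, where $X$ is a member. If $Y$ is a union of components of $M|X$, then $\lambda(Y)\leq\lambda(X)\leq w$ by~\ref{loss}. If moreover $\lambda(D)\leq2w$ and $\mu(Y\cap D)$ is large, then $M|(Y\cap D)$ has large pathwidth by~\eqref{eq:mu}. The pathwidth of a direct sum is the maximum over its summands, so one of these components is a piece $Q$ with $\mu(Q\cap D)$ large.

\begin{claim}\label{many}
If $\lambda(D)\leq2w$ and $\mu(D)$ is large, then there are $2w+3$ disjoint pieces $Q$ with $\mu(Q\cap D)$ large.
\end{claim}

\begin{proof}[Subproof]
Let $X$ be a member with $\mu(X\cap D)$ large, so that $M|(X\cap D)$ has large pathwidth. Suppose that the members $Y\subseteq X$ with $\mu(Y\cap D)>q$ form a chain. Extend it to a maximal chain of members inside $X$. This chain starts with a singleton, and its successive differences are members not in the chain. Intersecting it with $D$ and applying~\eqref{eq:chain} gives $\pw(M|(X\cap D))\leq 3w+q$. Therefore $X$ contains two disjoint members $Y$ with $\mu(Y\cap D)$ large. Start with $X=E$, repeat this step, and finally pass to pieces.
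\end{proof}

The induction on $k$ is used only in the next claim.

\begin{claim}\label{far}
Let $Q$ be a piece, let $\lambda(D)\leq2w$, and suppose that $\mu(Q\cap D)$ is large. Then
\begin{enumerate}
\item[(a)] there is a piece $Q'\subseteq Q$, skew to $E-Q$, with $\mu(Q'\cap D)$ large, and
\item[(b)] there is a set $V\subseteq Q$ with $\lambda_{M|Q}(V)=\lambda_M(V)\leq w$ and $\mu(V)$ large.
\end{enumerate}
\end{claim}

\begin{proof}[Subproof]
Say $Q$ is a component of $M|X_0$, where $X_0$ is a member. Let $M':=M/(E-Q)$ for~(a), and $M':=M|Q$ for~(b). By~\eqref{eq:mu}, $N:=M'|(Q\cap D)$ has large pathwidth. So, given $q\geq p$, we may assume by induction that $N$ has no $(k-1,q)$-hierarchy. Thus some member $X\subseteq X_0$ has $\lambda_N(X\cap Q\cap D)\geq k$ and $\mu(X\cap Q\cap D)>q$. Since $\mu(X)>p$, we have $\lambda_M(X)\leq k$. The set $V:=X\cap Q$ is a union of components of $M|X$, so
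\[
k\leq\lambda_{M'}(V)\leq\lambda_M(V)\leq\lambda_M(X)\leq k.
\]
This proves~(b). In~(a), contracting $E-Q$ does not lower the rank of $V$. So $V$ is skew to $E-Q$, and we pass to a piece in $V$.
\end{proof}

For the next two claims, suppose that $M$ is a rooted matroid with root $a$.

\begin{claim}\label{stem}
If $\pw(M)$ is large, then $M$ has a rooted minor $N\cdot\I$ with $\pw(N)$ large. The same holds for $N\parallel\I$.
\end{claim}

\begin{proof}[Subproof]
By~\ref{many} and~\ref{far}(a) with $D=E$, there is a piece $Q$ skew to $\{a\}$ with $\mu(Q)$ large. Choose a basis containing $a$ and a basis of $Q$. In its fundamental graph $G$, the set $Q$ is connected and contains no neighbour of $a$. Let $S$ consist of $Q$ and a shortest path from $a$ to $Q$. Then $M[S]$ is connected, and $a$ has a single neighbour $y$ in $G[S]$. So $\{a,y\}$ is a cocircuit of $M[S]$, and $M[S]=N\cdot\I$ for $N:=M[S]/y$. Since $Q\subseteq E(N)$, the pathwidth of $N$ is large by~\eqref{eq:mu}. The second statement follows by duality.
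\end{proof}

The next claim rests on a dichotomy familiar for graphs (compare~\cite{DT,GJNW}): the complicated parts either branch or line up.

\begin{claim}\label{split}
If $\pw(M)$ is large, then $M$ has a rooted minor $N_1\parallel N_2$ or $N_1\cdot N_2$ with $\pw(N_1)$ and $\pw(N_2)$ large.
\end{claim}

\begin{proof}[Subproof]
Fix a large $q$, and assume that $\pw(M)$ is large in terms of $q$. Let $U_1,\dots,U_m$ be skew pieces with $a\notin U_i$ and $\mu(U_i)>q$, where $m\geq 0$ is maximum. They contain no loops, so they are disjoint. Let $V_i\subseteq U_i$ be given by~\ref{far}(b) with $D=E$. For each $i$, extend a basis of $U_i-V_i$ to a basis of $U_i$. Extend the union of these to a basis $B$ of $M$, with fundamental graph $G$.

Each $G[U_i]$ is connected, and there are no edges between distinct $U_i$ and $U_j$. Moreover, all neighbours of $V_i$ lie in $U_i$. This is clear for the vertices of $V_i-B$. For those of $V_i\cap B$, note that
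\[
|B\cap V_i|=r(U_i)-r(U_i-V_i)=r(E)-r(E-V_i)
\]
by~\ref{far}(b), so $B-V_i$ spans $E-V_i$.

Let $S_i$ be the vertex set of the component of $G-U_i$ containing $a$. By~\ref{loss}, $\lambda(S_i)\leq\lambda(E-U_i)\leq w$. We show that there are distinct $i,j$ with $U_i\subseteq S_j$ and $U_j\subseteq S_i$. Suppose not. If $j\neq i$ and $U_j\not\subseteq S_i$, then the connected set $S_i\cup U_i$ avoids $U_j$, and so lies in $S_j$. Thus we can renumber so that $S_i\cup U_i\subseteq S_{i+1}$ for all $i<m$. By~\eqref{eq:chain}, one of the successive differences $D$ of the chain $\emptyset,S_1,\dots,S_m,E$ has $\mu(D)$ large. Note that $\lambda(D)\leq2w$, and that $D$ meets at most one $U_i$.

By~\ref{many} and~\ref{far}(a), there are $2w+3$ skew pieces $Q$ with $\mu(Q\cap D)$ large. The restriction to their union is a direct sum of connected matroids, so $D$ splits at most $2w$ of them. Hence two of them, say $Q_1$ and $Q_2$, lie in $D-a$. By~\ref{far}(a) again, each $Q_j$ contains a piece $Q_j'$ skew to $E-Q_j$ with $\mu(Q_j')>q$. Now $Q_1'$, $Q_2'$ and the sets $U_i$ disjoint from $D$ contradict the maximality of $m$.

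So we may assume that $U_1\subseteq S_2$ and $U_2\subseteq S_1$. Then the component $T$ of $G-(U_1\cup U_2)$ containing $a$ has neighbours in both $U_1$ and $U_2$. For $i=1,2$, use~\eqref{eq:mu} to choose a component $W_i$ of $G[V_i]$ with $\pw(M[W_i])$ large. Let $P_i\subseteq U_i$ be the interior of a shortest path from $T$ to $W_i$ in $G[T\cup U_i]$. It is non-empty, since $V_i$ has no neighbour in $T$. The set $S:=T\cup P_1\cup P_2\cup W_1\cup W_2$ is connected, and exactly one vertex of $S-W_i$ has a neighbour in $W_i$. Thus $N:=M[S]$ is connected and $\lambda_N(W_i)=1$.

It follows that $N$ is obtained by $2$-sums from connected matroids $N_0,N_1,N_2$, where $a,a_1,a_2\in E(N_0)$ and $E(N_i)=W_i+a_i$ for $i=1,2$. By~\eqref{eq:mu} applied in $N$, we have $\pw(N_i)\geq\pw(N|W_i)\geq\pw(M[W_i])-1$. Every element of a connected matroid can be deleted or contracted so as to keep it connected. So $N_0$ has a connected minor on $\{a,a_1,a_2\}$, which is $U_{1,3}$ or $U_{2,3}$.
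\end{proof}

We now show, by induction on $i+j$, that every rooted matroid in $\MM(k,p)$ of sufficiently large pathwidth has $\A_i$ or $\A_j^*$ as a rooted minor. This is trivial if $i=0$ or $j=0$. Otherwise, apply~\ref{split}. By duality, we may assume that it gives $N_1\parallel N_2$. By~\ref{stem} and induction, each of $N_1,N_2$ has $\A_{i-1}\cdot\I$ or $\A_j^*\cdot\I$ as a rooted minor. If the second outcome occurs, we obtain $\A_j^*$. If not, we obtain $\A_i$ by~\eqref{eq:rec}. Taking $i=j=\ell$ bounds the pathwidth of the connected matroids in $\MM(k,p)$, and hence of all matroids in $\MM(k,p)$.
\end{proof}

\section{Rigid Sets and Pairings}\label{sec:rigid}

In this section and the next, $n\geq1$ is fixed. We will create series and parallel pairs one at a time. A set $H$, of size $h$, holds one element from each pair made so far. A set $Z$, disjoint from $H$, holds the elements still available, which we call \emph{terminals}.

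A \emph{$t$-pairing} for $(M,H,Z)$ consists of a minor $N$ of $M$ with $H\subseteq E(N)$, distinct elements $z,y\in E(N)-H$ with $z\in Z$, and a set $Z'\subseteq E(N)-\{z,y\}$ of $t$ terminals, such that
\begin{itemize}
\item $(H+z)\cup Z'$ is well-linked in $N$, and
\item $\{z,y\}$ is a circuit of $N/H$ or a cocircuit of $N\del H$.
\end{itemize}
The pairing is \emph{parallel} if $\{z,y\}$ is a circuit of $N/H$, and \emph{internal} if $y\in Z$.

A set $R$ is \emph{solid} if $\max\{\lambda(S),\lambda(R-S)\}\geq\lambda(R)$ for all $S\subseteq R$. This is a variant of the titanic sets of tangle theory~\cite{RS91}. The set $H$ is \emph{rigid in $X$} if $H\subseteq X$, $\lambda(H)=h$, and $\lambda(S)>h$ whenever $H\subsetneq S\subseteq X$. Let $s=s(h)$ be the constant in~\ref{essential} below. Our goal in this section is to find pairings when there are many terminals on one side of a separation whose other side is solid.

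\begin{theorem}\label{rooted}
For all $h,t,c\geq0$ there is an integer $L$ with the following property. Let $M$ have no $U_{n,2n}$ minor, and let $(X,R)$ be a partition of $E$ with $R$ solid and $\lambda(X)\leq c$. Let $H$ be rigid in $X$, and let $Z\subseteq X-H$ satisfy $|Z|\geq L$ and $\kappa(H\cup Z,R)\geq h+t+n+s+1$. Then there is an internal $t$-pairing. If $Z$ is coindependent, then there is also a parallel $t$-pairing.
\end{theorem}

Solid sets are our source of well-linked sets.

\begin{lemma}\label{solid}
Let $R$ be solid. Then $R$ is solid in every minor whose ground set contains it, and every set $W\subseteq E-R$ with $\kappa(W,R)=|W|$ is well-linked.
\end{lemma}

\begin{proof}
The first statement follows from~\ref{loss}. For the second, let $S\subseteq E$ and $X:=E-R$. Replacing $S$ by its complement if necessary, we have $\lambda(R-S)\geq\lambda(R)$; that is, $\lambda(S\cup X)\geq\lambda(X)$. By submodularity, $\lambda(S)\geq\lambda(S\cap X)\geq\kappa(S\cap W,R)=|S\cap W|$.
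\end{proof}

Let $H$ be rigid in $X$. A non-empty set $T\subseteq X-H$ is \emph{tight} if $\lambda(H\cup T)=h+1$. By submodularity, the union and intersection of two intersecting tight sets are tight. An element $e\in X-H$ is \emph{contractible} if $H$ is rigid in $X-e$ in $M/e$, and \emph{deletable} if $H$ is rigid in $X-e$ in $M\del e$. It is \emph{essential} if it is neither.

Since $\lambda(H+e)=h+1$, neither operation changes $\lambda(H)$. So if $e$ is not contractible, then $\lambda_{M/e}(H\cup B)\leq h$ for some non-empty $B\subseteq X-(H+e)$. In this case $B$ and $B+e$ are tight, and $e\in\cl(H\cup B)$. We call $B$ a \emph{witness} for $e$. The dual statement holds if $e$ is not deletable.

For $h=0$, the next lemma amounts to the fact that an element of a connected matroid can always be removed without disconnecting it.

\begin{lemma}\label{essential}
For every $h\geq 0$ there is an integer $s=s(h)$ such that, if $H$ is rigid in $X$, then at most $s$ elements are essential.
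\end{lemma}

\begin{proof}
For each essential $e$, choose maximal tight sets $A_e$ and $B_e$, avoiding $e$, such that $e\in\cl^*(H\cup A_e)$ and $e\in\cl(H\cup B_e)$. Then $A_e+e$ and $B_e+e$ are tight. If $T$ is a tight set avoiding $e$, then $e$ is not in both $\cl(H\cup T)$ and $\cl^*(H\cup T)$, by rigidity. It follows that $A_e\cap B_e=\emptyset$ and $e\notin\cl(H\cup A_e)$. By maximality, every tight set that avoids $e$ and meets $A_e$ is contained in $A_e$.

Let $e$ and $f$ be distinct essential elements. If $B_e+e$ meets $A_f+f$, then $f\in B_e$ or $e\in A_f$, by the previous sentence applied to $f$ and the tight set $B_e+e$. The same holds with $e$ and $f$ exchanged. Therefore one of the following holds:
\begin{enumerate}
\item[(i)] $B_e+e$ is disjoint from $A_f+f$;
\item[(ii)] $B_f+f$ is disjoint from $A_e+e$;
\item[(iii)] $e\in A_f$ and $f\in A_e$;
\item[(iv)] $e\in B_f$ and $f\in B_e$.
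\end{enumerate}
If there are sufficiently many essential elements, then Ramsey's theorem gives $e_0,\dots,e_{h+1}$ such that all pairs $(e,f)=(e_j,e_i)$ with $j<i$ have the same outcome. Reversing the order or dualizing, we may assume that it is~(i) or~(iii).

For $1\leq i\leq h+1$, we define a set $A_i\subseteq A_{e_i}$ with $e_i\in\cl^*(H\cup A_i)$, such that $A_i+e_i$ is disjoint from $B_{e_j}+e_j$ for $1\leq j<i$. In case~(i), take $A_i:=A_{e_i}$. In case~(iii), take every $A_i$ equal to $A:=\bigcap_{j\geq1}A_{e_j}$. Both $A$ and $A+e_i$ are intersections of tight sets containing $e_0$, so they are tight. Since $e_i\notin\cl(H\cup A)$, we get $e_i\in\cl^*(H\cup A)$. The disjointness holds because $A+e_i\subseteq A_{e_j}$ for $1\leq j<i$.

Let $F_i:=\bigcup_{1\leq j\leq i}(B_{e_j}+e_j)$. The set $F_i-e_i$ contains $F_{i-1}$. It avoids $(H\cup A_i)+e_i$, which contains a cocircuit through $e_i$. So $F_i-e_i$ does not span $e_i$, whereas $H\cup(F_i-e_i)$ does. Hence $r_{M/F_i}(H)<r_{M/F_{i-1}}(H)$ for $i=1,\dots,h+1$. This is impossible, since $|H|=h$.
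\end{proof}

A \emph{pocket} is a set $P\supseteq H$ with $\lambda(P)=h+1$ that contains a terminal $z$ with $z\in\cl(P-z)$.

\begin{lemma}\label{findpocket}
Let $H$ be rigid in $X$, and let $e$ be a non-contractible element with witness $B$. Suppose that $e\in Z$, or that $e\notin Z$ and $Z$ is coindependent in $M$ but not in $M\del e$. Then $(H\cup B)+e$ is a pocket.
\end{lemma}

\begin{proof}
There is a circuit $C$ with $e\in C\subseteq(H\cup B)+e$, and it suffices to show that $C$ meets $Z$. This is clear if $e\in Z$. Otherwise, $Z+e$ contains a cocircuit through $e$, which cannot meet $C$ in $e$ alone.
\end{proof}

\begin{lemma}\label{usepocket}
Let $(X,R)$ be a partition of $E$ with $R$ solid and $H$ rigid in $X$, and let $Z\subseteq X-H$. If $P\subseteq X$ is a pocket and $\kappa(P\cup Z,R)\geq h+t+1$, then there is a parallel $t$-pairing with $y\in X$.
\end{lemma}

\begin{proof}
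By rigidity, $\kappa(P,R)=h+1$. So there is a set $Z'\subseteq Z-P$ of size $t$ with $\kappa(P\cup Z',R)=h+t+1$. Let $z\in P$ be a terminal spanned by $P-z$. Since $\kappa(H+z,E-P)=h+1$, by~\ref{linking} there is a set $J\subseteq P-(H+z)$ such that $H+z$ is independent and spanned by $E-P$ in $M/J$. Choose $J$ maximal, and put $N:=M/J$ and $P':=P-J$.

By maximality, $P'\subseteq\cl_N(H+z)$. In $N$, the element $z$ is spanned by $P'-z$ but not by $H$. So some $y\in P'-z$ lies outside $\cl_N(H)$, and $\{z,y\}$ is a circuit of $N/H$.

Every set between $H+z$ and $P'$ has $\lambda_N\geq h+1$. In particular $\lambda_N(E-P)=\lambda_M(E-P)=h+1$, so $\lambda_N$ and $\lambda_M$ agree on subsets of $E-P$ by~\ref{loss}. If $(H+z)\cup Z'\subseteq S\subseteq X-J$, then submodularity gives
\[
\lambda_N(S)\geq\lambda_N(S\cup P')=\lambda_M(S\cup P)\geq h+t+1.
\]
By~\ref{solid}, $(H+z)\cup Z'$ is well-linked in $N$.
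\end{proof}

\begin{proof}[Proof of~\ref{rooted}]
Call the elements of $X-(H\cup Z)$ \emph{spare}. We will only remove elements of $X$, so $R$ stays solid and $\lambda(X)\leq c$ stays true.

We begin with a reduction. If some $S$ with $H\cup Z\subseteq S\subsetneq X$ has $\lambda(S)=\kappa(H\cup Z,R)$, then shrinking $E-S$ to $R$ preserves all the hypotheses, with $S$ in place of $X$. So there is no such $S$ in a counterexample with $|E|$ minimum. In such a counterexample, therefore, deleting or contracting one spare element does not change $\kappa(H\cup Z,R)$.

\begin{claim}\label{coind}
There is an integer $L_0$ such that if $Z$ is coindependent, $|Z|\geq L_0$ and $\kappa(H\cup Z,R)\geq h+t+n+1$, and the other hypotheses of~\ref{rooted} hold, then there is a parallel $t$-pairing with $y\in X$.
\end{claim}

\begin{proof}[Subproof]
Take a counterexample with $|E|$ minimum. Suppose that some spare element $e$ is not essential. Contracting $e$ keeps $Z$ coindependent, so by minimality $e$ is not contractible. Thus $e$ is deletable, and by minimality $Z$ is not coindependent in $M\del e$. Now~\ref{findpocket} and~\ref{usepocket} give the pairing.

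So there are at most $s$ spare elements. As $Z$ is coindependent, $r(Z)=\lambda(Z)\leq c+h+s$. By Ramsey's theorem, if $L_0$ is large enough in terms of $c,h,n$, then $M|Z$ has a uniform restriction with $c+h+s+n$ elements. Its corank is at least $n$, so its rank is less than $n$. Hence $Z$ contains a circuit $C$ with $|C|\leq n$.

Contract the elements of $C$ one at a time, for as long as they are contractible. Rigidity forbids loops in $X-H$, so we reach a non-contractible terminal after fewer than $n$ contractions. At that point the remaining terminals still satisfy $\kappa(H\cup Z,R)\geq h+t+1$. Again~\ref{findpocket} and~\ref{usepocket} give the pairing.
\end{proof}

Let $L:=2^{s+1}L_0$. It remains to find an internal pairing. In a counterexample with $|E|$ minimum, every spare element is essential, so there are at most $s$ of them. We remove them at the cost of some terminals.

Let $e$ be spare. In both $M\del e$ and $M/e$, we have $\lambda(H)=h$, and every set between $H$ and $X-e$ has $\lambda\geq h$. Choose maximal such sets $Y_1$ and $Y_2$ with $\lambda_{M\del e}(Y_1)=\lambda_{M/e}(Y_2)=h$. By~\eqref{eq:BC} and rigidity, $\lambda(Y_1\cap Y_2)\leq h$, so $Y_1\cap Y_2=H$. Thus some $Y_i$ contains at most half of the terminals. Remove $e$ in the corresponding way, shrink $Y_i$ to $H$, and replace $Z$ by $Z-Y_i$. By the maximality of $Y_i$, the set $H$ is rigid in what remains of $X$. Also, $\kappa(H\cup Z,R)$ has dropped by at most $1$.

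After at most $s$ such steps, we have $X=H\cup Z$, $|Z|\geq2L_0$, and $\kappa(H\cup Z,R)\geq h+t+n+1$. Since $\kappa(H,R)=h$, there is a set $W\subseteq Z$ with $\kappa(H\cup W,R)=|H\cup W|=\kappa(H\cup Z,R)$. Then $\lambda(W)=|W|$, so $W$ is independent and coindependent. As $r(Z)+r^*(Z)\geq|Z|$, we may assume by duality that $r^*(Z)\geq L_0$. Extend $W$ to a coindependent set $Z_0\subseteq Z$ with $|Z_0|\geq L_0$, and apply~\ref{coind} to $Z_0$. The resulting pairing has $y\in X-H=Z$.
\end{proof}

\section{Finding Series and Parallel Pairs}\label{sec:pairs}

We now prove the result that drives the case of large branchwidth. Say that disjoint pairs $\{z_1,y_1\},\dots,\{z_t,y_t\}$ are \emph{well-linked} if $\{z_1,\dots,z_t\}$ is well-linked.

\begin{theorem}\label{pairs}
Let $t\geq1$, let $M$ have no $U_{n,2n}$ minor, and let $Z$ be a well-linked set that is sufficiently large in terms of $n$ and $t$. Then
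\begin{enumerate}
\item[(a)] some minor of $M$ has $t$ well-linked pairs $\{z_i,y_i\}$ with $z_i\in Z$, all of which are circuits, and
\item[(b)] some minor of $M$ has $t$ well-linked pairs $\{z_i,y_i\}\subseteq Z$, which are all circuits or all cocircuits.
\end{enumerate}
\end{theorem}

The first step is to find a single pairing. The idea is to remove non-terminals until a separation as in~\ref{rooted} first appears.

\begin{lemma}\label{step}
Let $h,t,b\geq0$, and let $M$ have no $U_{n,2n}$ minor. Let $H\cup Z$ be well-linked, where $|H|=h$ and $Z$ is sufficiently large in terms of $n,h,t,b$. Then
\begin{enumerate}
\item[(a)] there is a parallel $t$-pairing, and
\item[(b)] if every minor of $M$ with ground set contained in $Z$ has branchwidth at most $b$, then there is an internal $t$-pairing.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove both parts together. Let $d:=h+t+n+s+b+1$ and $c:=d+h+1$, and let $L>c$ satisfy~\ref{rooted}. Assume that $|Z|\geq2^{c+1}L$, and keep only $2^cL$ of its elements as terminals. Then $\lambda(Z)=|Z|=2^cL$, so $Z$ is coindependent.

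Write $\omega(S):=|S\cap Z|$. A set $S$ is \emph{small} if $\omega(S)\leq|Z|/2$. A set $R\subseteq E-H$ is \emph{heavy} if
\[
\omega(R)\geq2^{\lambda(R)}L\qquad\text{and}\qquad\omega(E-R)\geq L.
\]
A heavy set has $\lambda(R)\leq c<L$, so by well-linkedness $M$ has none.

Well-linkedness also gives $\lambda(S)\geq h$ for every small $S\supseteq H$, with strict inequality if $S$ meets $Z$. Choose a maximal set $Y$ with $H\subseteq Y\subseteq E-Z$ and $\lambda(Y)=h$, and shrink $Y$ to $H$. The resulting minor contains $H\cup Z$ and has the following properties:
\begin{enumerate}
\item[(i)] $\lambda(H)=h$, and $\lambda(S)>h$ for every small $S\supsetneq H$;
\item[(ii)] if we are proving~(a), then $Z$ is coindependent;
\item[(iii)] there is no heavy set.
\end{enumerate}
Replace $M$ by a minimal minor containing $H\cup Z$ with these properties.

\begin{claim}\label{lopsided}
If $T$ contains $H$ or is disjoint from $H$, and $\lambda(T)\leq d$, then $\omega(T)<L$ or $\omega(E-T)<L$.
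\end{claim}

\begin{proof}[Subproof]
We may assume that $T\cap H=\emptyset$. Both $T$ and $E-(H\cup T)$ have $\lambda\leq d+h=c-1$, and one of them has at least $2^{c-1}L$ terminals. By~(iii), the other has fewer than $L$.
\end{proof}

\begin{claim}\label{remove}
For some $e\notin H\cup Z$, at least one of $M\del e$ and $M/e$ satisfies~\textup{(i)}.
\end{claim}

\begin{proof}[Subproof]
Suppose first that at most $s$ elements lie outside $H\cup Z$. In~(a), this gives $r(M)\leq h+s\leq d$, so any half of $Z$ violates~\ref{lopsided}. In~(b), a hierarchy of $M|Z$ of width at most $b$ has a member $T$ with $|Z|/3\leq|T|\leq2|Z|/3$. Then $\lambda_M(T)\leq b+h+s\leq d$, again violating~\ref{lopsided}.

So we can choose $s+1$ elements outside $H\cup Z$. Removing one of them does not change $\lambda(H)$. Suppose that both ways of removing each of them violate~(i). Each violation is given by a small set $S\supsetneq H$ with $\lambda_M(S)\leq h+1$, and $\omega(S)<L$ by~\ref{lopsided}. Let $X$ consist of these $2(s+1)$ sets and the chosen elements. Since $2(s+1)\leq2^{c-1}$, the set $X$ is small. Thus $H$ is rigid in $X$, with $s+1$ essential elements. This contradicts~\ref{essential}.
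\end{proof}

\textbf{Case 1.} Some $M'\in\{M\del e,M/e\}$ satisfies both~(i) and~(ii).

By minimality, $M'$ has a heavy set $R$. Choose it with $\lambda_{M'}(R)$ minimum, and let $X:=E(M')-R$. We check that~\ref{rooted} applies to $M'$ and the terminals in $X$, of which there are at least $L$.

If $R$ had a partition into two sets of smaller connectivity, then the one with more terminals would be heavy. So $R$ is solid in $M'$. Similarly, a set $R'\supseteq R$ that avoids $H$, has the same terminals as $R$, and has smaller connectivity would be heavy. Hence $\kappa_{M'}(H\cup(Z\cap X),R)=\lambda_{M'}(R)$. This value is at most $c$, and it is at least $\lambda_M(R)-1\geq d$ by~\ref{lopsided}. Finally, if $H\subsetneq S\subseteq X$ and $\lambda_{M'}(S)\leq h$, then $\omega(S)<L$ by~\ref{lopsided}, contrary to~(i) for $M'$. So $H$ is rigid in $X$, and~\ref{rooted} gives the required pairing.

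\textbf{Case 2.} Neither minor satisfies both~(i) and~(ii).

Contraction preserves~(ii). So we are proving~(a), the set $Z$ is not coindependent in $M\del e$, and some small set $S\supsetneq H$ has $\lambda_{M/e}(S)\leq h$. By~\ref{findpocket}, $P:=S+e$ is a pocket, and $\omega(P)<L$ by~\ref{lopsided}. Choose $X\supseteq P$ with $\lambda(X)\leq d$ and $\omega(X)<L$, such that $\omega(X)$ is maximum. Let $R:=E-X$. As $X$ is small, $H$ is rigid in $X$.

Every set $T\supseteq P\cup(Z\cap X)$ with $\omega(T)<L$ has $\lambda(T)\geq d$. Otherwise, adding one terminal to $T$ gives a set with $\lambda\leq d$, which has fewer than $L$ terminals by~\ref{lopsided} and contradicts the choice of $X$. Hence $\kappa(P\cup(Z\cap X),R)=\lambda(R)=d$.

In any partition of $R$ into two sets, one of them, say $R_1$, has at least $L$ terminals. If $\lambda(R_1)<d$, then $T:=E-R_1$ has fewer than $L$ terminals by~\ref{lopsided}, contrary to the previous paragraph. So $R$ is solid, and~\ref{usepocket} gives a parallel $t$-pairing.
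\end{proof}

Repeated use of~\ref{step} gives pairs, each of which is a circuit once the earlier ones are contracted. The next lemma turns these into genuine circuits. It is a form of a result of Geelen and Nelson~\cite[Section 3]{GN} on matroids with two disjoint bases; we prove the version that we need.

\begin{lemma}\label{clean}
For every $t\geq1$ there is an integer $m$ with the following property. Let $N$ have no $U_{n,2n}$ minor, and suppose that its ground set consists of a basis $z_1,\dots,z_m$ and further elements $y_1,\dots,y_m$, where
\[
y_i\in\cl(\{z_1,\dots,z_i\})-\cl(\{z_1,\dots,z_{i-1}\}).
\]
Then some minor of $N$ is a direct sum of $t$ two-element circuits, each containing some $z_i$.
\end{lemma}

\begin{proof}
We may discard an index $i$ by contracting $z_i$ and deleting $y_i$. For $j\leq n$ and $i_1<\dots<i_{2j}$, ask whether replacing $z_{i_1},\dots,z_{i_j}$ by $y_{i_{j+1}},\dots,y_{i_{2j}}$ in the given basis yields a basis. Discarding other indices does not affect the answer. By Ramsey's theorem, we may assume that $m=4n^2t$ and that the answer depends only on $j$. If it is always yes, then there is a $U_{n,2n}$ minor on $z_1,\dots,z_n,y_{n+1},\dots,y_{2n}$. So it is no for some $j\leq n$.

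Let $Q_i:=\{z_1,y_1,\dots,z_i,y_i\}$, which has rank $i$. If $\lambda(Q_i)\geq j$, then $z_{i+1},\dots,z_m$ together with some $j$ of $y_{i+1},\dots,y_m$ form an independent set. Extending it to a basis from $z_1,\dots,z_i$ gives the answer yes for $j$. Thus $\lambda(Q_i)<n$. Cut the sequence of pairs into $2nt$ \emph{windows} of $2n$ consecutive pairs. Each window $W$ has $\lambda(W)\leq2n-2$.

Take a maximal skew family of windows. If it has fewer than $t$ members, then contract them all and repeat. Each round lowers the rank, and hence the connectivity, of every remaining window. So after at most $2n-2$ such rounds we find $t$ skew windows. Restricting to their union gives a direct sum of minors $N_W$, one on each of these windows.

Let $Z_W$ be the set of elements $z_i$ in $W$. It is independent in $N$ and avoids the basis $y_1,\dots,y_m$, so $\lambda_N(Z_W)=2n$. By~\ref{loss}, $\lambda_{N_W}(Z_W)\geq2n-\lambda_N(W)>0$. Hence some $z_i$ is neither a loop nor a coloop of $N_W$, and so lies in a $U_{1,2}$ minor of $N_W$.
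\end{proof}

\begin{proof}[Proof of~\ref{pairs}]
The argument below proves~(a), and it proves~(b) under the extra hypothesis in~\ref{step}(b), for any fixed $b$. This suffices. Indeed, if some minor with ground set contained in $Z$ has sufficiently large branchwidth, then~(b) follows by applying~\ref{welllinked} and~(a) to that minor.

Let $m$ be given by~\ref{clean}. Apply the appropriate part of~\ref{step} $2m$ times, with a suitably decreasing sequence of parameters $t$. Start with $H=\emptyset$, and after each step replace $(M,H,Z)$ by $(N,H+z,Z')$. We obtain minors $M_1,\dots,M_{2m}$ and pairs $\{z_i,y_i\}$. Put $H_i:=\{z_1,\dots,z_i\}$ and $H:=H_{2m}$. We can arrange that $H\cup Z'$ is well-linked in $M_{2m}$, where $Z'$ is a set of $4m$ further terminals. In~(a), every step is parallel. In~(b), every $y_i$ is in $Z$, and by duality we may assume that at least $m$ steps are parallel.

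Write $M_i$ as a restriction of $M/J_i$, where $J_1\subseteq\dots\subseteq J_{2m}=:J$ and $J$ is independent. Let $N:=M/J$. Then $H\cup Z'$ is well-linked in $N$. In particular, $H$ is independent in $N$ and spans no element of $Z'$.

If step $i$ is parallel, then $(J_i\cup H_i)+y_i$ contains a circuit of $M$ through $y_i$ and $z_i$. As $J\cup H$ is independent, $y_i\notin J\cup H$, and $y_i\in\cl_N(H_i)-\cl_N(H_{i-1})$. Let $F$ consist of $H$ and the elements $y_i$ from $m$ parallel steps. Apply~\ref{clean} to $N|F$ with the other $m$ elements $z_i$ contracted. We obtain a set $K\subseteq F$, and $t$ disjoint two-element circuits of $N/K$ contained in $F$, with a transversal $W\subseteq H$ that is independent in $N/K$.

It remains to show that $W$ is well-linked in $N/K$. We have $F\cap Z'=\emptyset$ and $2m\leq\lambda_N(F)\leq r_N(F)=2m$, so $F$ is coindependent in $N$. Let $S\subseteq E(N/K)$. Replacing $S$ by its complement if necessary, we have $|Z'-S|\geq2m$. Put $S':=S\cup K$. By well-linkedness, $\lambda_N(S'\cup F)\geq2m=\lambda_N(F)$. Hence, by submodularity,
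\[
\lambda_N(S')\geq\lambda_N(S'\cap F)=r_N(S'\cap F)\geq r_N(K)+|S\cap W|.
\]
Therefore $\lambda_{N/K}(S)\geq\lambda_N(S')-r_N(K)\geq|S\cap W|$.
\end{proof}

\section{Proof of Main Theorems}\label{sec:proofs}

We first settle the case of large branchwidth.

\begin{theorem}\label{large}
For all $\ell,n\geq1$, every matroid of sufficiently large branchwidth has $\A_\ell$, $\A_\ell^*$ or $U_{n,2n}$ as a minor.
\end{theorem}

\begin{proof}
Suppose that the class $\CC$ of matroids with none of these minors has unbounded branchwidth. Let $Q$ be a rooted matroid built from $\I$ by series and parallel compositions, so that its non-root elements form a two-terminal series-parallel network. For $Z\subseteq E(M)$, let $M(Z,Q)$ be obtained by replacing each element of $Z$ by a copy of this network, using series and parallel extensions. If $N$ is a minor of $M$ and $W\subseteq Z\cap E(N)$, then $N(W,Q)$ is a minor of $M(Z,Q)$.

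Say that $\CC$ \emph{carries} $Q$ if there are matroids $M$ with arbitrarily large well-linked sets $Z$ such that $M(Z,Q)\in\CC$. These matroids $M$ are in $\CC$. So is $Q$, because an element of a well-linked set of size at least $2$ lies in a $U_{1,2}$ minor of $M$. By~\ref{welllinked}, $\CC$ carries $\I$.

Suppose that $\CC$ carries $Q$. Let $N$ and $\{z_i,y_i\}$ be given by~\ref{pairs}(a), let $W:=\{z_1,\dots,z_t\}$, and let $N':=N\del\{y_1,\dots,y_t\}$. Placing each $y_i$ on the same side as $z_i$ does not change the order of a separation, so $W$ is well-linked in $N'$. Moreover, $N'(W,Q\parallel\I)$ is isomorphic to $N(W,Q)\in\CC$. Thus $\CC$ carries $Q\parallel\I$. In the same way, the dual of~\ref{pairs}(a) shows that $\CC$ carries $Q\cdot\I$, and~\ref{pairs}(b) shows that it carries $Q\parallel Q$ or $Q\cdot Q$.

Now suppose that $\CC$ carries some $Q$ that has both $\A_i$ and $\A_j^*$ as rooted minors. Then it carries $Q':=(Q\parallel\I)\cdot\I$, which has $\A_i\cdot\I$ and $\A_j^*\parallel\I$ as rooted minors. It therefore carries $Q'\parallel Q'$ or $Q'\cdot Q'$. By~\eqref{eq:rec}, the first of these has rooted minors $\A_{i+1}$ and $\A_j^*$, and the second has rooted minors $\A_i$ and $\A^*_{j+1}$. Starting from $\I$, after $2\ell$ rounds we find that $\CC$ contains $\A_\ell$ or $\A_\ell^*$, a contradiction.
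\end{proof}

\begin{proof}[Proof of~\ref{mainA} and~\ref{main}]
The matroids with no $\A_\ell$, $\A_\ell^*$ or $U_{n,2n}$ minor have bounded branchwidth by~\ref{large}, and hence bounded pathwidth by~\ref{small}. This is~\ref{mainA}, and~\ref{main} follows by~\ref{universal}.
\end{proof}

\begin{proof}[Proof of~\ref{fundamental}]
The edges at the apex of $\widehat F$ form a basis of $M(\widehat F)$ whose fundamental graph is the $1$-subdivision of $F$. The complementary basis of $M^*(\widehat F)$ has the same fundamental graph. By~\ref{mainA} and~\ref{universal}, a matroid $M$ of sufficiently large pathwidth with no $U_{n,2n}$ minor has one of these two matroids as a minor. Every fundamental graph of a minor of $M$ is an induced subgraph of a fundamental graph of $M$.
\end{proof}

We end with the resulting characterization of bounded pathwidth.

\begin{theorem}
A minor-closed class of matroids has bounded pathwidth if and only if it omits some uniform matroid, the cycle matroid of some apex-forest, and the cycle matroid of some outerplanar graph. None of these three conditions follows from the other two. The first holds automatically for classes representable over a fixed finite field.
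\end{theorem}

\begin{proof}
Every uniform matroid is a minor of some $U_{n,2n}$, so the conditions are sufficient by~\ref{main}. They are necessary by~\ref{unbounded}, and because $\pw(U_{n,2n})=n$.

For their independence, note that uniform matroids have no $M(K_4-e)$ minor, where $K_4-e$ is an outerplanar apex-forest, and that graphic matroids have no $U_{2,4}$ minor. The apex-forest $K_{2,3}$ is not outerplanar, so no $\A_\ell^*$ has an $M(K_{2,3})$ minor. Dually, no $\A_\ell$ has an $M^*(K_{2,3})$ minor, although some $\A_\ell^*$ does.

Finally, $U_{q,2q}$ has a $U_{2,q+2}$ minor, and so is not representable over $\mathrm{GF}(q)$.
\end{proof}

\end{document}
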